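# NP search problems separate all levels of relativized bounded arithmetic, even with approximate counting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kołodziejczyk and Thapen showed that, relative to an oracle, $T^1_2$ with the weak pigeonhole principle for $\mathrm{P}^{\mathrm{NP}}$ functions does not prove all $\forall\Sigma^b_1$ consequences of $T^2_2$. We prove the corresponding statement at every level: $T^k_2$ with the weak pigeonhole principle for $\mathrm{P}^{\Sigma^p_k}$ functions does not prove all $\forall\Sigma^b_1$ consequences of $T^{k+1}_2$. In particular, the NP search problems of the relativized theories $T^k_2$ form a strict hierarchy. The same construction gives, for every $d$, an exponential separation of depth-$d$ from depth-$(d+1)$ Frege refutations on 3-CNFs.

## 1. Introduction

All theories, formula classes and machines are relativized to an oracle symbol $\alpha$. As in [KT22], $T^k_2$ is $\mathrm{PV}$ with $\Sigma^b_k$ induction, $T_2=\bigcup_k T^k_2$, and $\forall\mathrm{PV}(\mathbb N)$ is the set of universal $\mathrm{PV}$ sentences true for every oracle. True $\forall\Sigma^b_1$ sentences correspond to total NP search problems.

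Let $\mathrm{APC}_{k+1}$ be $T^k_2$ together with the surjective weak pigeonhole principle
$$\forall a,b\ge1\ \forall\bar z\ \exists v<a(|b|+1)\ \forall u<a|b|\quad f(u,\bar z)\ne v$$
for all $\mathrm P^{\Sigma^p_k}$ functions $f$. Thus $\mathrm{APC}_2$ is Jeřábek's theory of approximate counting [Jeř09]. The version of the principle used in [KT22] is the special case $b=1$.

### Previous results

The theories $T^k_2$ were known to be distinct, but through sentences whose quantifier complexity grows with $k$ [BK94]. For $\forall\Sigma^b_1$ sentences, only $\mathrm{PV}$, $T^1_2$ and $T^2_2$ had been separated (see [CK98]).

Answering a question of [BKT14], Kołodziejczyk and Thapen [KT22] proved that $\mathrm{APC}_2+\forall\mathrm{PV}(\mathbb N)$ does not prove the totality of CPLS, a complete search problem for $T^2_2$ [KST07]. It remained open whether $T_2$ proves any $\forall\Sigma^b_1$ sentence, or even any $\forall\Sigma^b_2$ sentence, that $T^2_2$ does not.

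In propositional logic, exponential separations of depth $d$ from depth $d+1$ were known for refuting formulas whose depth grows with $d$ [Kra94]. For CNFs, Impagliazzo and Krajíček [IK02] proved a superpolynomial separation, and a superquasipolynomial one was open [Pud20]. Thapen [Tha24, Open Problem 1] calls this separation question the major open problem of the area, and lists [IK02] and [KT22] among its frontiers. I know of no later improvement.

### New results

**Theorem 1.** For every $k\ge0$ there is a $\forall\Sigma^b_1$ sentence $\Phi_k$ that is provable in $T^{k+1}_2$ but not in $\mathrm{APC}_{k+1}+\forall\mathrm{PV}(\mathbb N)$.

The case $k=1$ gives the main theorem of [KT22]. For every $k\ge2$ the result is new, even with $T^k_2$ in place of $\mathrm{APC}_{k+1}$.

The game induction problem $\mathrm{GI}_k$ is many-one complete for the NP search problems provably total in $T^k_2$ [ST11].

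**Corollary 2.** For every $k\ge1$, $\mathrm{GI}_{k+1}$ is not provably total in $\mathrm{APC}_{k+1}$ and is not polynomial-time Turing reducible to $\mathrm{GI}_k$. The class of NP search problems provably total in $T_2$ has no complete problem.

The next theorem uses the standard bounded-depth calculus recalled in Section 7, in which depth 0 is resolution.

**Theorem 3.** Fix $d\ge0$. For $n$ ranging over large powers of two, there are 3-CNFs, constructible in time $\mathrm{poly}(n)$, that have depth-$(d+1)$ refutations of size $\mathrm{poly}(n)$ and require depth-$d$ refutations of size at least $2^{n^{1/5}}$. The lower bound holds even if the inputs of the depth-$d$ formulas may be conjunctions or disjunctions of up to $n^{1/5}$ literals.

For $d=0$, these 3-CNFs have short bounded-depth refutations and are exponentially hard for $\mathrm{Res}(\log)$.

### The method

We define an operation $L$ on unsatisfiable constraint systems that makes them one quantifier harder to refute while keeping all constraints local.

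Each variable is replaced by a block of cells. Every cell holds a value and may be *marked*, which is an NP property. The original value is the one held by an unmarked cell. We need local constraints guaranteeing two facts:

- every block has an unmarked cell;
- if some cells hold a forbidden combination of values, then one of them is marked.

A function that directly named the marked cell could leak which cells are unmarked. We therefore certify both facts through long chains of pointers. In a random instance, erasing a tiny fraction of the data hides which cells are unmarked, while any few short terms are likely to survive the erasure. This yields a switching lemma.

Several ingredients come from earlier work.

- Raising the depth by a substitution and lowering it by a switching lemma [Hås86] follows [Kra94, BK94].
- Constraints (A1) and (A2) below adapt CPLS. Discarding terms that exhibit a solution resembles the legal restrictions of [PT19, KT22].
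- The purpose of (B0)–(B3) is inspired by witness indistinguishability [FS90].
- Lemma 8 is Razborov's encoding argument [Raz95], in a form close to Kelley's [Kel21].
- Section 6 uses a universal axiomatization in the style of [KPT91], and the random witnesses of Wilkie's theorem (see [Kra95]).

## 2. The principles

Write $[q]=\{0,\dots,q-1\}$. An *atom* is an equation $v=b$, and a *term* is a conjunction of atoms. A *system* consists of finitely many variables, each with a domain of the form $[2^e]$ with $e\ge1$, and a list of *forbidden terms*. It is a *$(q,r)$-system* if all domains have size at most $q$ and every forbidden term has between 1 and $r$ atoms.

A *violation* in a total assignment is a forbidden term that the assignment satisfies. Decision trees query whole variables.

### 2.1 The base system

Let $n\ge16$ be a power of two. The $(n,2)$-system $F_0(n)$ has variables $X_s(u)$ with domain $[n]$, for $s\in[n]$ and $1\le u<n$. Its forbidden terms, with $u,v\ne0$, are
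$$X_0(1)=0,\qquad X_s(u)=v\wedge X_{s+1}(v)=0\quad(s<n-1),\qquad X_{n-1}(u)=v.$$

**Lemma 4.** There is a distribution on assignments to $F_0(n)$ under which every decision tree of depth $h$ outputs a violation with probability at most $2(h+1)/n$.

*Proof.* Let $u_0=u_n=1$, and choose $u_1,\dots,u_{n-1}$ independently and uniformly from $\{1,\dots,n-1\}$. Put $X_s(u_s)=u_{s+1}$ and set all other variables to 0. The only violation is $X_{n-1}(u_{n-1})=1$. At the cost of one more query, a successful tree queries this variable. We may assume $h+1\le n/2$.

Call a query to $X_s(u)$, with $s\ge1$, a *guess* if $X_{s-1}(u_{s-1})$ has not yet been queried. The guess is *lucky* if $u=u_s$. Success with fewer than $n$ queries requires a lucky guess. Until the first lucky guess, the relevant $u_s$ is conditionally uniform on the unqueried positions of its layer. So each guess is lucky with probability at most $1/(n-1-h)\le2/n$. ∎

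### 2.2 The lift

Let $F$ be a $(q,r)$-system with variables $x_i$, where $q\ge16$ is a power of two and $2\le r\le q$. Put
$$Q=q^9,\qquad P=\{1,\dots,Q-1\}.$$
Let $F^+$ be $F$ with the additional forbidden terms $x_i=b\wedge x_i=b'$, for all $i$ and all $b\neq b'$. No assignment satisfies an additional term.

A *cell* is a pair $(i,j)$ with $j\in[Q]$. The cells with first coordinate $i$ form *block $i$*. Each cell has a variable $y_{i,j}$ with the same domain as $x_i$.

A *link* $g$ consists of a forbidden term $E_g=\bigwedge_{\ell=1}^m(x_{i_\ell}=b_\ell)$ of $F^+$ and a tuple $(j_1,\dots,j_m)\in[Q]^m$. Its cells are the pairs $(i_\ell,j_\ell)$, and we write
$$Y_g=\bigwedge_{\ell=1}^m(y_{i_\ell,j_\ell}=b_\ell).$$

Besides the variables $y_{i,j}$, the system $L(F)$ has the following variables, all with domain $[Q]$. Here $u\in[Q]$ and $p\in P$, and we call $s$ the *layer*.

- For each block $i$: $\mathrm{root}_i$; $f_{i,s}(u)$ for $0\le s<Q$; and $G_{i,s}(u,p)$ for $0\le s\le Q$.
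- For each link $g$: $\sigma_g$; and $H_{g,s}(p)$ for $0\le s\le Q$.

Its forbidden terms are as follows, for all $u,v\in[Q]$, $p,p'\in P$ and $s<Q$.

- **(A1)** $\mathrm{root}_i=u\ \wedge\ G_{i,0}(u,p)=p'$
- **(A2)** $f_{i,s}(u)=v\ \wedge\ G_{i,s+1}(v,p)=p'\ \wedge\ G_{i,s}(u,p')=0$
- **(B0)** $\sigma_g=0$
- **(B1)** $Y_g\ \wedge\ \sigma_g=p\ \wedge\ H_{g,0}(p)=0$
- **(B2)** $H_{g,s}(p)=p'\ \wedge\ H_{g,s+1}(p')=0$
- **(B3)** $H_{g,Q}(p)=p'\ \wedge\ \bigwedge_{\ell=1}^m\big(G_{i_\ell,Q}(j_\ell,p')=0\big)$

Thus $L(F)$ is a $(q^9,r+2)$-system. A triple $(i,s,u)$ is *marked* if $G_{i,s}(u,p)\ne0$ for some $p$. A cell $(i,j)$ is marked if $(i,Q,j)$ is.

Define $F_{k+1}(n)=L(F_k(n))$, regarding $F_k(n)$ as an $(n^{9^k},2k+2)$-system. For fixed $k$, variables and forbidden terms are named by constant-length tuples of $O(\log n)$-bit numbers. The atoms of a forbidden term are read directly from its name. In particular, $F_k(n)$ has size $\mathrm{poly}(n)$.

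Let the oracle code an assignment, with $\alpha(\langle v,h\rangle)$ giving bit $h$ of variable $v$. The $\forall\Sigma^b_1$ sentence $\Phi_k$ says:

> For every power of two $n\ge16$, the assignment to $F_k(n)$ coded by $\alpha$ has a violation.

## 3. Provability

**Proposition 5.** $T^{k+1}_2\vdash\Phi_k$.

*Proof.* For $k=0$, assume there is no violation and use induction on $s$ for the formula $\exists u\,X_s(u)\ne0$.

Suppose the proposition holds for $k$. Work in a model of $T^{k+2}_2$ in which $\alpha$ codes an assignment to $L(F_k(n))$ with no violation.

*Every block has an unmarked cell.* By (A1), $(i,0,\mathrm{root}_i)$ is unmarked. By (A2), if $(i,s,u)$ is unmarked then so is $(i,s+1,f_{i,s}(u))$. Apply $\Sigma^b_2$ induction on $s$.

*If $Y_g$ holds, then a cell of $g$ is marked.* By (B0), (B1), (B2) and $\Sigma^b_1$ induction, every layer $s$ has some $p$ with $H_{g,s}(p)\ne0$. Now apply (B3).

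Applying the second fact to the additional terms of $F^+$ shows that all unmarked cells of a block hold the same value. Let $x_i$ be that value, and let the predicate $\beta$ code $x$. The two facts imply that $x$ has no violation of $F_k(n)$.

A bit of $x_i$ is 1 if and only if it is 1 in some unmarked cell of block $i$. Equivalently, it is 1 in every unmarked cell of the block. So $\beta$ has both a $\Sigma^b_2(\alpha)$ and a $\Pi^b_2(\alpha)$ definition.

Now use Buss's original language [Bus86] with a predicate for the oracle, over which the $\mathrm{PV}$ symbols are definable in $S^1_2$. Substituting the appropriate definition for each occurrence of $\beta$ turns any $\Sigma^b_{k+1}(\beta)$ formula into a $\Sigma^b_{k+2}(\alpha)$ formula. Hence the model, with $\beta$ as its oracle, satisfies $T^{k+1}_2$ and falsifies $\Phi_k$. This contradicts the induction hypothesis. ∎

## 4. A switching lemma for the lift

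Keep the notation of Section 2.2. Call a term over $L(F)$ *admissible* if it contains no atom $\sigma_g=0$.

**Lemma 6 (lifting lemma).** There is a distribution on maps $\pi$, from assignments for $F$ to assignments for $L(F)$, with the following properties.

- **(a)** Each coordinate of $\pi(x)$ depends on at most $r$ coordinates of $x$.
- **(b)** Every violation in $\pi(x)$ has the form $\sigma_g=0$, and in that case $E_g$ is a violation of $F$ in $x$.
- **(c)** Let $1\le t\le q$, and fix any list of admissible terms with at most $q$ atoms each. With probability at least $1-2^{-t}$, there is a decision tree of depth less than $t$ that, on every $x$, finds the first term in the list satisfied by $\pi(x)$, or reports that there is none.

### 4.1 The distribution

Make the following choices uniformly and independently.

- An *address* $a_i\in[Q]$ for each block.
- A permutation $u_{i,s}$ of $[Q]$ for each $i$ and $s<Q$. Let $u_{i,Q}$ be the identity.
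- A *key* $\kappa_{i,s}(j)\in P$ for each $i$, $0\le s\le Q$ and $j\in[Q]$. Put $\kappa_{i,-1}(j)=1$.
- An injection $h_{g,s}:\{1,\dots,m\}\to P$ for each link $g$ and $0\le s\le Q$, where $m$ is the number of atoms of $E_g$.
- An assignment $\eta$ to all the variables $y_{i,j}$.

Introduce an auxiliary variable $\mathrm{start}_g$ for each link. Call the variables $\mathrm{root},f,G,H,\mathrm{start}$ *static*. We define an assignment $z$ to them.

In block $i$, put
$$\mathrm{root}_i=u_{i,0}(a_i),\qquad f_{i,s}(u_{i,s}(j))=u_{i,s+1}(j)\quad\text{for all }j,$$
$$G_{i,s}\big(u_{i,s}(j),\kappa_{i,s}(j)\big)=\kappa_{i,s-1}(j)\quad\text{for }j\ne a_i.$$
All other $G$ variables are 0. So $(i,a_i)$ is the only unmarked cell of block $i$.

For a link $g$, let $D_g=\{\ell:j_\ell\ne a_{i_\ell}\}$ index its marked cells. For $\ell\in D_g$, put
$$H_{g,s}(h_{g,s}(\ell))=h_{g,s+1}(\ell)\quad(s<Q),\qquad H_{g,Q}(h_{g,Q}(\ell))=\kappa_{i_\ell,Q}(j_\ell).$$
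All other $H$ variables are 0. Put $\mathrm{start}_g=h_{g,0}(\min D_g)$ if $D_g\ne\emptyset$, and $\mathrm{start}_g=0$ otherwise.

The assignment $\pi(x)$ agrees with $z$ on $\mathrm{root},f,G,H$. Its remaining values are
$$y_{i,j}=\begin{cases}x_i&\text{if }j=a_i,\\ \eta_{i,j}&\text{otherwise,}\end{cases}\qquad\qquad \sigma_g=\begin{cases}\mathrm{start}_g&\text{if }Y_g\text{ holds},\\ 1&\text{otherwise.}\end{cases}$$

Property (a) is immediate. By construction, $\pi(x)$ satisfies no term of type (A1), (A2), (B1), (B2) or (B3). If $\sigma_g=0$, then $Y_g$ holds and every cell of $g$ is an address cell. So $x$ satisfies $E_g$, which therefore belongs to $F$. This proves (b).

### 4.2 A small erasure hides the addresses

Put $K=q^5$.

**Lemma 7.** Using additional randomness, one can define a partial assignment $V\subseteq z$ such that $(a,z,V)$ is independent of $\eta$ and the following hold.

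1. Conditioned on any value of $(a,z)$, each atom true in $z$, other than those of the form $\mathrm{start}_g=0$, is missing from $V$ with probability at most $3q^{-3}$.
2. Conditioned on any value of $V$, the set $A=\{(i,a_i)\}_i$ of address cells satisfies $\Pr[B\subseteq A]\le K^{-|B|}$ for every set $B$ of cells.

*Proof.* Independently for each block, choose a uniformly random $K$-element set $R_i\subseteq[Q]$ containing $a_i$. Choose independent uniform *cut layers* $c_i,c_g\in[Q]$ for all blocks and links. Put
$$O_g=\{\ell:j_\ell\notin R_{i_\ell}\}\subseteq D_g.$$

We first relabel the data at and below the cuts. Let $\theta_i$ swap $a_i$ and $\min R_i$. Let $\theta_g$ swap $\min D_g$ and $\min O_g$ if $O_g\neq\emptyset$, and let it be the identity otherwise. A swap of an element with itself is the identity. Define
$$u'_{i,s}=u_{i,s}\circ\theta_i,\quad \kappa'_{i,s}=\kappa_{i,s}\circ\theta_i\quad(s\le c_i),\qquad\quad h'_{g,s}=h_{g,s}\circ\theta_g\quad(s\le c_g).$$
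Above the cuts, and in particular in layer $Q$, the primed data equal the unprimed data.

Obtain $V$ from $z$ by erasing the values of:

- all variables $f_{i,c_i}(\cdot)$ and $H_{g,c_g}(\cdot)$;
- $G_{i,s}(u'_{i,s}(j),\kappa'_{i,s}(j))$, for all $s$ and all $j\in R_i$;
- $H_{g,s}(h'_{g,s}(\ell))$, for all $s$ and all $\ell\notin O_g$;
- $\mathrm{start}_g$, whenever $O_g=\emptyset$.

These variables are erased whether or not their value is 0.

*Proof of 2.* Let $\Omega=(R,c,u',\kappa',h')$. For fixed $(a,R,c)$, the relabelling is a bijection of the space of choices $(u,\kappa,h)$. Therefore $(u',\kappa',h')$ is uniform and independent of $(a,R,c)$. It follows that, given $\Omega$, the vector $a$ is uniform on $\prod_iR_i$. This gives the required inequality conditioned on $\Omega$, so it suffices to show that $\Omega$ determines $V$.

The set of erased variables is defined from $\Omega$. The unerased values are as follows.

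- $\mathrm{root}_i=u'_{i,0}(\min R_i)$.
- For $s\ne c_i$, we have $f_{i,s}(u'_{i,s}(j))=u'_{i,s+1}(j)$, since layers $s$ and $s+1$ are relabelled in the same way.
- The swap $\theta_i$ permutes $R_i$ and fixes everything else. Hence $G_{i,s}(u'_{i,s}(j),\kappa'_{i,s}(j))=\kappa'_{i,s-1}(j)$ for $j\notin R_i$. Every other unerased $G$ variable is 0.
- The swap $\theta_g$ permutes $D_g$, which contains $O_g$. Hence, for $\ell\in O_g$ and $s\ne c_g$, the value of $H_{g,s}(h'_{g,s}(\ell))$ is $h'_{g,s+1}(\ell)$ if $s<Q$, and $\kappa'_{i_\ell,Q}(j_\ell)$ if $s=Q$. Every other unerased $H$ variable is 0.
- If $O_g\ne\emptyset$, then $\mathrm{start}_g=h'_{g,0}(\min O_g)$.

All of these depend only on $\Omega$.

*Proof of 1.* Condition on $a$, on the permutations $u$, on the keys $\kappa_{i,s}(j)$ with $j\ne a_i$, and on the positions $h_{g,s}(\ell)$ with $\ell\in D_g$. These data determine $(a,z)$, so it suffices to prove the bound under this conditioning. The sets $R_i$, the cuts, the keys $\kappa_{i,s}(a_i)$ and the positions $h_{g,s}(\ell)$ with $\ell\notin D_g$ remain random.

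A root is never erased. An $f$ variable is erased with probability $1/Q$.

Since $\theta_i$ permutes $R_i$, the variable $G_{i,s}(u_{i,s}(j),p)$ is erased exactly when $j\in R_i$ and $p=\kappa_{i,s}(j)$. For $j\ne a_i$ this has probability at most $(K-1)/(Q-1)\le K/Q$. For $j=a_i$ it has probability $1/(Q-1)$.

For a link $g$, we have $\Pr[O_g\ne D_g]\le rK/Q$. Suppose $O_g=D_g$, so that $\theta_g$ is the identity. Then $\mathrm{start}_g$ is erased only if its value is 0. The variable $H_{g,s}(p)$ is erased only if $s=c_g$, or $p=h_{g,s}(\ell)$ for some $\ell\notin D_g$. Each such $h_{g,s}(\ell)$ is uniform on at least $Q-r$ positions.

In every case the probability is at most
$$\frac{rK}{Q}+\frac1Q+\frac r{Q-r}\le\frac{3rK}{Q}\le3q^{-3}.\qquad∎$$

### 4.3 Switching when the free variables are hidden

Let $\Lambda$ be a list of consistent terms in the variables $y$, let $A$ be a set of these variables, and let $\eta$ be a total assignment to them. The *canonical tree* $T(\Lambda,A,\eta)$ takes as input an assignment to $A$. It maintains a partial assignment, initially $\eta$ restricted to the complement of $A$.

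In each round it selects the first term that the partial assignment does not contradict. If there is none, or if all variables of that term are assigned, it stops. Otherwise it queries all unassigned variables of the term and records the answers. The tree thus finds the first term satisfied by the input on $A$ together with $\eta$ outside $A$.

**Lemma 8.** Suppose each term of $\Lambda$ has at most $w$ atoms. Let $A$ be random with $\Pr[B\subseteq A]\le K^{-|B|}$ for all $B$, and let $\eta$ be uniform and independent of $A$. If $\delta=2wq^2/K\le1/2$, then $T(\Lambda,A,\eta)$ has depth at least $t$ with probability at most $2\delta^t$.

*Proof.* The tree depends only on $A$ and on $\eta$ outside $A$. Whenever its depth is at least $t$, choose a path with at least $t$ queries, as a function of those data. Follow the path to the end of the round containing the $t$-th query. Let $\tau_1,\dots,\tau_e$ be the selected terms and $B_1,\dots,B_e$ the disjoint sets of variables queried in these rounds. Let $B=\bigcup_hB_h\subseteq A$.

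For $m\ge t$, let $p_m$ be the probability that the depth is at least $t$ and $|B|=m$. Call $\eta$ *aligned* if it agrees with $\tau_h$ on $B_h$ for every $h$. Given $A$ and $\eta$ outside $A$, this has probability at least $q^{-m}$.

Make a record listing, for each of the $m$ queries, its position in the selected term, its answer, and whether it ends a round. There are at most $(2wq)^m$ records.

If $\eta$ is aligned, then $\eta$ and the record determine $B$, without knowledge of $A$. To see this, let $\eta_h$ be $\eta$ with $B_1,\dots,B_{h-1}$ overwritten by the recorded answers. Then $\eta_h$ satisfies $\tau_h$ and extends the partial assignment held at the start of round $h$. So $\tau_h$ is the first term satisfied by $\eta_h$. From $\tau_h$ and the record we obtain $B_h$ and $\eta_{h+1}$.

For fixed $\eta$, each record therefore decodes to at most one $m$-element set. That set lies in $A$ with probability at most $K^{-m}$. Hence $p_mq^{-m}\le(2wq/K)^m$, so $p_m\le\delta^m$. Sum over $m\ge t$. ∎

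### 4.4 Proof of Lemma 6(c)

We first eliminate the variables $\sigma_g$. For each term $\tau$ in the list, consider the $y$ variables that occur in $\tau$, or in some $Y_g$ such that $\sigma_g$ occurs in $\tau$. Replace $\tau$ by consecutive terms, one for each assignment to these variables consistent with $\tau$, by adding that assignment to $\tau$.

Each new term decides the relevant $Y_g$. Treat each of its atoms $\sigma_g=p$ as follows.

- If $Y_g$ is true, replace the atom by $\mathrm{start}_g=p$.
- If $Y_g$ is false and $p=1$, delete the atom.
- If $Y_g$ is false and $p\ne1$, delete the term.

The first satisfied new term determines the first satisfied old term. Every new term has at most $rq\le q^2$ atoms in the $y$ variables and at most $q$ static atoms. By admissibility, none contains an atom $\mathrm{start}_g=0$.

For a partial assignment $W$ to the static variables, let $\Lambda_W$ list the $y$-parts of the new terms whose static atoms all belong to $W$. The tree $T(\Lambda_z,A,\eta)$ solves our problem, where a query to $y_{i,a_i}$ is a query to $x_i$. It remains to bound its depth.

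Fix $(a,z,\eta)$ for which the depth is at least $t$, and fix a path with at least $t$ queries. Its first $t$ queries come from at most $t$ selected terms. These terms have at most $tq\le q^2$ static atoms in total. By Lemma 7(1), all of those atoms belong to $V$ with probability at least $1-3/q\ge1/2$.

In that event, $\Lambda_V$ is a sublist of $\Lambda_z$ that retains these selected terms. On the same input, its canonical tree selects the same terms in these rounds, so it also makes at least $t$ queries. Thus
$$\Pr[\operatorname{depth}T(\Lambda_z,A,\eta)\ge t]\le2\Pr[\operatorname{depth}T(\Lambda_V,A,\eta)\ge t].$$

Now condition on $V$. The list $\Lambda_V$ is fixed, and $\eta$ is uniform and independent of $A$. By Lemma 7(2), Lemma 8 applies with $w=q^2$ and $\delta=2/q\le1/8$. The right-hand side is therefore at most $4\cdot8^{-t}\le2^{-t}$. ∎

## 5. Iterating the lifting lemma

Both lower bounds follow from one statement about nested searches for least witnesses.

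A *$k$-level program* over $F_k(n)$ is a finite set of *gates*. The gates of level 0 are the variables of $F_k(n)$. A gate $\gamma$ of level $j\in\{1,\dots,k\}$ has a list of $b_\gamma\ge0$ *tests*, numbered from 0, and takes values in $\{0,\dots,b_\gamma\}$. A test is a decision tree that queries gates of level below $j$ and accepts or rejects. The intended value of $\gamma$ is the index of its first accepting test, or $b_\gamma$ if there is none.

A *valuation* assigns values to all gates, not necessarily the intended ones. It is *sound* if test $e$ of $\gamma$ accepts whenever $\gamma$ has value $e<b_\gamma$. An *error* in a valuation is either

- a violation of $F_k(n)$ in the level-0 values, or
- a pair $(\gamma,e)$ such that test $e$ of $\gamma$ accepts but $\gamma$ has value greater than $e$.

**Proposition 9.** Fix $k$, let $n$ be a large power of two, and put $t=\lfloor n^{1/4}\rfloor$. Consider a $k$-level program with fewer than $2^t$ gates of positive level, whose tests have depth at most $t$. There is a distribution on sound valuations under which every depth-$t$ decision tree querying gates outputs an error with probability $O(n^{-1/2})$.

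*Proof.* Implied constants depend only on $k$. We choose maps $\pi_k,\pi_{k-1},\dots,\pi_1$ in that order, where $\pi_i$ sends assignments for $F_{i-1}$ to assignments for $F_i$.

Before stage $j$, for $j=1,\dots,k$, each gate of level below $j$ has a decision tree of depth $O(t)$ over $F_{k-j+1}$ that defines its value. Initially, each level-0 gate queries itself.

At stage $j$, substitute these trees into the tests of each level-$j$ gate $\gamma$. Test $e$ becomes a tree $T_{\gamma,e}$ over $F_{k-j+1}$ of depth $O(t^2)\le n$. Regard its paths as terms. For each $\gamma$, list the admissible accepting paths of $T_{\gamma,0},T_{\gamma,1},\dots$, in that order.

By Lemma 6(c) and a union bound, we can fix $\pi_{k-j+1}$ so that, for every such $\gamma$, a tree of depth less than $t$ over $F_{k-j}$ finds the first satisfied path in its list. Define the value of $\gamma$ to be the index of the test containing that path, or $b_\gamma$ if there is no such path. Compose the trees of all lower gates with $\pi_{k-j+1}$. By Lemma 6(a), their depths grow by only a constant factor. This completes the stage.

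After stage $k$, each assignment $x^0$ for $F_0$ determines assignments $x^i=\pi_i(x^{i-1})$ and a valuation whose level-0 part is $x^k$. The valuation is sound by construction, and each gate value is computed by $O(t)$ queries to $x^0$.

We claim that, given an error, $O(t^2)$ further queries find a violation in $x^0$. By repeated use of Lemma 6(b), it suffices to find a violation in some $x^i$. An error of the first kind already is one. For an error $(\gamma,e)$ at level $j$, compute the path of $T_{\gamma,e}$ on $x^{k-j+1}$. This path accepts. If it were admissible, $\gamma$ would have value at most $e$. So it contains an atom $\sigma_g=0$, which is a violation in $x^{k-j+1}$.

A depth-$t$ tree that finds an error thus gives a tree of depth $O(t^2)$ that finds a violation in $x^0$. Draw $x^0$ as in Lemma 4. The success probability is $O(t^2/n)=O(n^{-1/2})$. ∎

## 6. Unprovability

### 6.1 A universal theory

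Let $\mathcal L_0$ be the language of $\mathrm{PV}$. Obtain $\mathcal L_{j+1}$ from $\mathcal L_j$ in two steps. First add a function symbol $\mu_\varphi(b,\bar z)$ for each open $\mathcal L_j$ formula $\varphi(e,\bar z)$. Then add a symbol for each clocked polynomial-time machine with oracle access to $\alpha$ and finitely many of the $\mu$ symbols introduced so far.

Finally, add to $\mathcal L_k$ a symbol $\nu_f(a,b,\bar z)$ for each $\mathcal L_k$ function $f(u,\bar z)$. No machine and no formula $\varphi$ has access to the $\nu$ symbols.

A *standard structure* has universe $\mathbb N$ and an arbitrary oracle $\alpha$. It interprets the $\mu$ and $\nu$ symbols by arbitrary functions satisfying $\mu_\varphi(b,\bar z)\le b$ and $\nu_f(a,b,\bar z)\le a(|b|+1)$. Machine symbols are interpreted by running the machines.

Let $U$ have the following universal axioms.

- **(U1)** All universal $\mathcal L_k$ sentences true in every standard structure.
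- **(U2)** If $e<b$ and $\varphi(e,\bar z)$, then $\mu_\varphi(b,\bar z)\le e$ and $\varphi(\mu_\varphi(b,\bar z),\bar z)$.
- **(U3)** If $a,b\ge1$ and $u<a|b|$, then $\nu_f(a,b,\bar z)<a(|b|+1)$ and $f(u,\bar z)\ne\nu_f(a,b,\bar z)$.

We check that $U$ proves $\mathrm{APC}_{k+1}+\forall\mathrm{PV}(\mathbb N)$. It contains $\forall\mathrm{PV}(\mathbb N)$ by (U1). By (U2),
$$\exists e<b\ \varphi(e,\bar z)\ \leftrightarrow\ \big(\mu_\varphi(b,\bar z)<b\wedge\varphi(\mu_\varphi(b,\bar z),\bar z)\big).$$
By induction on $j\le k$, every $\Sigma^b_j$ formula is therefore equivalent in $U$ to an open $\mathcal L_j$ formula.

Induction for open $\mathcal L_k$ formulas follows from (U1), since binary search finds a failed induction step in every standard structure. So $U$ proves $T^k_2$. Each $\mathrm P^{\Sigma^p_k}$ function is provably equal to the $\mathcal L_k$ function that simulates its machine, answering oracle queries by their open equivalents. Hence (U3) gives the weak pigeonhole principle for these functions.

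### 6.2 Proof of Theorem 1

By Proposition 5, it remains to show that $U\nvdash\Phi_k$. Write $\Phi_k$ as $\forall n\,\exists e\,R(n,e)$ with $R$ open, and suppose $U$ proves it.

By Herbrand's theorem, finitely many instances of the axioms of $U$ logically imply a disjunction
$$R(n,e_1(n))\vee\dots\vee R(n,e_c(n)),$$
where $n$ is the only variable in the instances and in the terms $e_i$. All function symbols have polynomial growth rate, uniformly over standard structures. So, for some constant $C$ and all large $n$, every subterm of these formulas has a value of length at most $|n|^C$.

**The program.** Fix a large power of two $n$. Take the $\mu$ symbols used by these formulas, directly or through machines. Close this set under passing from $\mu_\varphi$ to the symbols used by $\varphi$. The result is finite.

For each such symbol and each tuple $(b,\bar z)$ of numbers of length at most $|n|^C$, create a gate. Its level is the least $j$ with $\mu_\varphi\in\mathcal L_j$. Its tests evaluate $\varphi(e,\bar z)$ for $e<b$. Calls to $\mu$ symbols are answered by the corresponding gates, and calls to $\alpha$ by the level-0 gates. Any call with no corresponding gate is answered by 0.

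This is a $k$-level program with $2^{\mathrm{polylog}(n)}$ gates and tests of depth $\mathrm{polylog}(n)$. With the same convention, every valuation interprets $\mathcal L_k$ as in a standard structure, so it satisfies (U1).

**Finding an error.** Given a sound valuation, evaluate the finitely many Herbrand terms from the inside out. Whenever a new value $\nu_f(a,b,\bar z)$ with $a,b\ge1$ is needed, choose it uniformly from $[a(|b|+1)]$. Let all other $\nu$ values be 0. Then evaluate the axiom instances and the formulas $R(n,e_i(n))$. This takes $\mathrm{polylog}(n)$ queries to gates.

The valuation determines $f$ independently of the random choices. So each new $\nu_f$ value lies outside $\{f(u,\bar z):u<a|b|\}$ with conditional probability at least $1/(|b|+1)$. There are only constantly many choices. Hence all the instances of (U3) hold with probability at least $1/\mathrm{polylog}(n)$.

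When they hold, either some $R(n,e_i(n))$ is true or an instance of (U2) is false. In the first case we have found a violation of $F_k(n)$. In the second case we have $e<b$ with $\varphi(e,\bar z)$. If $\mu_\varphi(b,\bar z)\le e$, soundness would make the instance true. So $\mu_\varphi(b,\bar z)>e$, and we have found an error of the second kind.

This randomized procedure finds an error in every sound valuation with probability at least $1/\mathrm{polylog}(n)$. By averaging, some fixing of its random choices does as well under the distribution of Proposition 9. For large $n$ this is a contradiction. ∎

### 6.3 Proof of Corollary 2

By [KT22, Lemma 4], for $k\ge1$ the NP search problems provably total in $\mathrm{APC}_{k+1}+\forall\mathrm{PV}(\mathbb N)$ are closed under polynomial-time Turing reductions. This class contains $\mathrm{GI}_k$. It does not contain the problem $\Phi_k$, which reduces to $\mathrm{GI}_{k+1}$ by Proposition 5 and [ST11]. So it does not contain $\mathrm{GI}_{k+1}$, and $\mathrm{GI}_{k+1}$ does not reduce to $\mathrm{GI}_k$.

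Finally, a problem provably total in $T_2$ is provably total in some $T^k_2$ with $k\ge1$. Then $\Phi_k$ does not reduce to it. ∎

## 7. Bounded-depth Frege

Formulas are built from literals by unbounded $\bigwedge$ and $\bigvee$, with negation defined by De Morgan's laws. Literals have depth 0. A *cedent* is a finite set of formulas, read as a disjunction. A refutation of a CNF is a sequence of cedents ending in the empty cedent. Each cedent is a clause of the CNF, is an axiom $\{\lambda,\neg\lambda\}$ for a literal $\lambda$, or follows from earlier cedents by weakening or one of the rules
$$\frac{\Gamma,\varphi_e}{\Gamma,\bigvee_i\varphi_i}\qquad\qquad\frac{\Gamma,\varphi_i\ \text{ for all }i}{\Gamma,\bigwedge_i\varphi_i}\qquad\qquad\frac{\Gamma,\varphi\qquad\Gamma,\neg\varphi}{\Gamma}.$$
The depth of a refutation is the maximum depth of its formulas. Its size is its number of symbols.

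Encode each variable of a system in binary. Let $[v\ne b]$ be the clause in the bits of $v$ that is false exactly when $v=b$. Let $\mathrm{CNF}(F)$ contain, for each forbidden term, the union of the clauses $[v\ne b]$ over its atoms. The clauses of $\mathrm{CNF}(F_k(n))$ have width $O(\log n)$.

To obtain a 3-CNF $C_k(n)$, replace each clause $\lambda_1\vee\dots\vee\lambda_m$ with $m>3$ by
$$\lambda_1\vee\xi_1,\qquad\neg\xi_{h-1}\vee\lambda_h\vee\xi_h\quad(1<h<m),\qquad\neg\xi_{m-1}\vee\lambda_m,$$
using fresh variables $\xi_h$. We prove Theorem 3 for $C_{d+2}(n)$.

### 7.1 The lower bound

Put $k=d+2$. Interpret each $\xi_h$ as $\lambda_{h+1}\vee\dots\vee\lambda_m$. Every propositional variable is then a function of $O(1)$ variables of $F_k(n)$, and a false clause of $C_k(n)$ identifies a violation.

Call a formula *small* if it has at most $n^{1/5}$ occurrences of literals. Give small formulas *rank* 0. The rank of any other formula is one more than the maximum rank of its immediate subformulas. Suppose there is a refutation of size less than $2^{n^{1/5}}$ whose formulas all have rank at most $d$. This covers both versions of the lower bound.

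We build a $k$-level program, and simultaneously define when a formula or cedent is *true* in a valuation.

- Small formulas are evaluated directly from the level-0 gates.
- Suppose $\varphi$ is a disjunction that is not small, and $\varphi$ or $\neg\varphi$ occurs as a subformula in the refutation. Give $\varphi$ a gate whose level is its rank and whose tests ask whether its disjuncts are true. Call $\varphi$ true if the gate's value is the index of a test. Otherwise call $\neg\varphi$ true.
- Give each cedent a gate of level $d+1$ whose tests ask whether its members are true. Call the cedent true if the gate's value is the index of a test.
- Add a top gate of level $d+2$ whose tests ask, in the order of the refutation, whether each cedent is false.

For large $n$, this program satisfies the hypotheses of Proposition 9. We obtain a contradiction by finding an error in any sound valuation with $O(n^{1/5})$ queries.

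Whenever we learn that test $e$ of a gate accepts, we check that the gate has value at most $e$. If it does not, we output that error. So assume below that these checks pass.

The empty cedent is false. Hence the top gate names a cedent $\Gamma$, which is false by soundness. Any member of $\Gamma$ that we examine must be false, by the check at the gate of $\Gamma$. Thus $\Gamma$ is not an axiom. If it is an initial clause, we obtain a violation, which is an error.

Otherwise we find a premise $\Gamma'$ of $\Gamma$ such that either $\Gamma'\subseteq\Gamma$, or $\Gamma'\subseteq\Gamma\cup\{\psi\}$ with $\psi$ false.

- For weakening, take the premise.
- For a cut, take the premise whose cut formula is false.
- For $\bigvee$-introduction, the introduced disjunction is false. By the check at its gate, the disjunct in the premise is false.
- For $\bigwedge$-introduction, the introduced conjunction is false. By soundness, the gate of its negation names a false conjunct. Take the corresponding premise.

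In the last two cases, use direct evaluation if the introduced formula is small.

Since $\Gamma'$ precedes $\Gamma$, the check at the top gate shows that $\Gamma'$ is true. By soundness, its gate names a true member. That member belongs to $\Gamma$, which gives an error at the gate of $\Gamma$. ∎

### 7.2 The upper bound

Resolution derives $\mathrm{CNF}(F_k(n))$ from $C_k(n)$ in polynomial size. It therefore suffices to give polynomial-size refutations of $\mathrm{CNF}(F_k(n))$ of depth $k-1$, for each $k\ge1$.

We use weakening freely. By *resolving over $v$* we mean deriving $\Gamma$ from the cedents $\Gamma,[v\ne b]$ for all $b$, by a binary tree of cuts on the bits of $v$. For a lift $L(F)$, define the clauses
$$M(i,s,u)=\bigcup_{p\in P}[G_{i,s}(u,p)\ne0],\qquad N(i,j,b)=[y_{i,j}\ne b]\cup M(i,Q,j).$$
The first says that $(i,s,u)$ is marked. The second says that cell $(i,j)$ is marked or does not hold $b$.

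**Lemma 10.** The following have polynomial-size derivations from $\mathrm{CNF}(L(F))$, using only weakening and cuts on literals.

1. The clause $\bigcup_\ell N(i_\ell,j_\ell,b_\ell)$, for any link $g$.
2. Any cedent $\Gamma$, given the cedents $\Gamma,N(i,j,b)$ for a fixed $i$ and all $j,b$.

*Proof.* (1) Let $\Delta=\bigcup_\ell M(i_\ell,Q,j_\ell)$. We derive $\Delta,[H_{g,s}(p)\ne p']$ for all $p,p'\in P$, by downward induction on $s$. For $s=Q$, weaken (B3). For $s<Q$, resolve over $H_{g,s+1}(p')$, using (B2) and the induction hypothesis. Finally, resolve over $H_{g,0}(p)$ using (B1), and then over $\sigma_g$ using (B0).

(2) Resolving over $y_{i,j}$ gives $\Gamma,M(i,Q,j)$ for every $j$. Suppose we have $\Gamma,M(i,s+1,v)$ for every $v$. Fix $u,v$ and put
$$\Delta=\Gamma\cup[f_{i,s}(u)\ne v]\cup M(i,s,u).$$
Weakening (A2) gives $\Delta,[G_{i,s+1}(v,p)\ne p']$ for all $p,p'\in P$. Starting from $\Delta,M(i,s+1,v)$, resolve over $G_{i,s+1}(v,p)$ for each $p$ in turn to obtain $\Delta$. Resolving over $f_{i,s}(u)$ then gives $\Gamma,M(i,s,u)$.

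Once layer 0 is reached, the same argument with (A1) gives $\Gamma,[\mathrm{root}_i\ne u]$ for every $u$. Resolve over $\mathrm{root}_i$. ∎

**The case $k=1$.** Name blocks by the variables of $F_0$. We derive $N(X_s(u),j,v)$ for all $u,j$ and all $v\ne0$, by downward induction on $s$. For $s=n-1$ this is Lemma 10(1). For smaller $s$, Lemma 10(1) gives
$$N(X_s(u),j,v),\ N(X_{s+1}(v),j',0)\qquad\text{for all }j'.$$
The induction hypothesis gives $N(X_{s+1}(v),j',v')$ for all $j'$ and all $v'\ne0$. Apply Lemma 10(2) to block $X_{s+1}(v)$.

Finally, Lemma 10(1) also gives $N(X_0(1),j,0)$ for all $j$. Lemma 10(2), applied to block $X_0(1)$, yields the empty clause. This is a resolution refutation.

**The inductive step.** We turn a depth-$d$ refutation of $\mathrm{CNF}(F)$ into a depth-$(d+1)$ refutation of $\mathrm{CNF}(L(F))$, with polynomial overhead.

For a literal $\lambda$ on a bit of $x_i$, let $\lambda_j$ be the corresponding literal on $y_{i,j}$. Let $A_{\lambda,j}$ be the conjunction of $\lambda_j$ and the negations of all literals in $M(i,Q,j)$. This formula has depth 1. Translate the refutation recursively as follows.

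- A literal $\lambda$ that is a member of a cedent or an input of a disjunction is replaced by the $Q$ formulas $A_{\lambda,j}$.
- A literal $\lambda$ that is an input of a conjunction is replaced by the $Q$ formulas $\neg A_{\neg\lambda,j}$.

The translation raises depth by at most one and commutes with negation on formulas other than literals. We need two kinds of auxiliary cedents.

First, if the value $b$ makes $\lambda$ true, then
$$A_{\lambda,j},\ N(i,j,b)\tag{1}$$
follows from axioms by $\bigwedge$-introduction. This is because $N(i,j,b)$ contains the negation of every conjunct of $A_{\lambda,j}$.

Second, for all $j,j'$ we can derive
$$\neg A_{\lambda,j},\ \neg A_{\neg\lambda,j'}.\tag{2}$$
Indeed, for all $b,b'$ we can derive $\neg\lambda_j,\lambda_{j'},N(i,j,b),N(i,j',b')$. For $b=b'$ this is a weakening of an axiom. For $b\ne b'$ it follows from Lemma 10(1), applied to an additional term of $F^+$. Resolve over $y_{i,j}$ and $y_{i,j'}$, and use $\bigvee$-introduction to obtain (2).

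We now simulate the refutation line by line.

*Axioms.* The translation of $\{\lambda,\neg\lambda\}$ follows from (1) and Lemma 10(2), since every value makes one of the two literals true.

*Initial clauses.* Let $\Gamma$ be the translation of the clause for a forbidden term $\bigwedge_{\ell=1}^m(x_{i_\ell}=b_\ell)$. By $m$ rounds of Lemma 10(2), it suffices to derive $\Gamma,\bigcup_\ell N(i_\ell,j_\ell,b'_\ell)$ for all tuples $\bar j,\bar b'$. There are polynomially many, as $m$ is bounded by a constant. If $\bar b'=\bar b$, use Lemma 10(1). Otherwise some $b'_\ell$ makes a literal of the clause true, and we use (1).

*Rules.* Weakening translates directly, as do inferences whose active formulas are not literals. A $\bigvee$-introduction from a literal becomes $Q$ introductions. For the remaining cases, observe that from $\Gamma,A_{\lambda,0},\dots,A_{\lambda,Q-1}$ and (2), $Q$ cuts derive $\Gamma,\neg A_{\neg\lambda,j'}$ for any $j'$. These are the premises needed for a literal conjunct in a $\bigwedge$-introduction. Cutting them against the translation of the other premise simulates a cut on $\lambda$.

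Starting from $k=1$ and applying this step $d+1$ times gives a polynomial-size refutation of $C_{d+2}(n)$ of depth $d+1$. This completes the proof of Theorem 3. ∎
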